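\documentclass[a4paper,10pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathcal G}
\newcommand{\ve}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ima}{\operatorname{Im}}
\newcommand{\sech}{\operatorname{sech}}

\title{A nonvanishing Stokes constant and nonexistence of small single-hump breathers in the $\phi^4$ model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study time-periodic solutions of finite energy for the $\phi^4$ model on the line. Dashen, Hasslacher and Neveu constructed such breathers to all orders in their amplitude. In 1987 Segur and Kruskal argued, by matched asymptotics and a numerical computation, that this series does not correspond to an exact solution. We prove their claim: the model has no small single-hump breather with frequency just below the mass. The proof continues a breather to complex values of the space variable and passes to the limit near its singularity. A rational change of the unknown turns the limit problem into a quadratic Volterra system. Explicit estimates then show that the second harmonic of this system cannot cross its resonance.
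\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main result}
This paper deals with the $\phi^4$ model in one space dimension,
\begin{equation}\label{phi4}
\partial_t^2\phi-\partial_x^2\phi=\tfrac12(\phi-\phi^3),\qquad \phi=\phi(t,x)\in\R ,
\end{equation}
normalized so that the mass at the vacuum $\phi=1$ equals one. A \emph{breather of frequency $\omega$} is a $C^2$ solution $\phi\not\equiv1$, of period $2\pi/\omega$ in $t$, such that $\phi-1\in H^1((0,2\pi/\omega)\times\R)$.

For $\ve=\sqrt{1-\omega^2}$ small, \eqref{phi4} has a formal breather \cite{DHN},
\begin{equation}\label{DHN}
\phi=1-\frac{2\ve}{\sqrt3}\sech(\ve x)\cos(\omega t)+\ve^2(\cdots)+\ve^3(\cdots)+\cdots,
\end{equation}
in which every term is periodic and exponentially localized. The question is whether \eqref{DHN} is the expansion of a true breather.

Put $m(x)=\max_t|\phi(t,x)-1|$. We say that a breather has a \emph{single hump} if there are no points $x_1<x_2<x_3$ with $m(x_2)<\frac12\min(m(x_1),m(x_3))$. This holds in particular when $m$ is unimodal.

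\begin{thm}\label{main}
There exists $\delta>0$ such that \eqref{phi4} has no single-hump breather with frequency $\omega\in[\frac23,1)$ and $\sup|\phi-1|\le\delta$. Moreover, no sequence of breathers with $\ve\to0$ agrees with the first two terms of \eqref{DHN} up to a uniform error $o(\ve)$.
\end{thm}

No symmetry of the solution and no regularity in $\omega$ are assumed. Theorem \ref{humps} below is a more detailed statement.

\subsection{Breathers of Klein--Gordon equations}
The sine-Gordon equation has an explicit family of breathers, and this is expected to be exceptional. Coron \cite{Co} showed that the frequency of a breather cannot exceed the mass. Kichenassamy \cite{Ki} characterized sine-Gordon through the convergence of breather series. Denzler \cite{De} and Birnir, McKean and Weinstein \cite{BMW} proved that the sine-Gordon family does not persist under perturbation. Kowalczyk, Martel and Mu\~noz \cite{KMM} excluded small breathers that are odd in $x$, for odd nonlinearities. None of these results applies to \eqref{DHN}.

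\medskip
For the $\phi^4$ model the obstruction is exponentially small in $\ve$. Segur and Kruskal \cite{SK} located it near the pole $x=i\pi/(2\ve)$ of \eqref{DHN}. They predicted that the second harmonic radiates with an amplitude proportional to $e^{-\sqrt3\pi/(2\ve)}$. The factor of proportionality is a Stokes constant of an \emph{inner equation} without parameters. They evaluated it numerically; see also Boyd \cite{Bo} and Fodor, Forg\'acs, Horv\'ath and Mezei \cite{FFHM}.

\medskip
The closest rigorous work is due to Gomide, Guardia, Seara and Zeng \cite{GGSZ}. For a class of \emph{odd} analytic nonlinearities they justified the Segur--Kruskal scheme and computed the splitting of the stable and unstable manifolds. They deduced that small single-bump breathers do not exist when the Stokes constant is nonzero, and proved that it is nonzero for a \emph{generic} nonlinearity in their class. The nonlinearity of \eqref{phi4} is not odd about the vacuum, and a genericity theorem does not decide a given equation. To our knowledge, the original problem of \cite{SK} has remained open.

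\subsection{Ideas of the proof}
As in \cite{We,GGSZ} we regard $x$ as the evolution variable, and as in \cite{SK,GGSZ} we approach the complex pole. We first show that each end of a small breather looks like \eqref{DHN}, up to a bounded distance from the pole. If the two ends belong to the same hump, a normal family argument produces a solution of the inner equation which decays in a whole half-plane. This step needs no exponentially small estimate.

\medskip
The main difficulty is to exclude that solution. The Stokes constant found in \cite{SK,FFHM} is smaller than $10^{-2}$, whereas the first term in its natural expansion is of order one. We remove most of this cancellation by the substitution
\[
\phi=\frac{1-w}{1+w}.
\]
It sends the kink, and also the complex homogeneous solution used by Brown \cite{Br}, to pure exponentials. The equation for $w$ is quadratic. If $y$ is the inner variable, the second harmonic of $w$ is of order $y^{-6}$, while that of $\phi$ is of order $y^{-2}$.

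\medskip
We then take an inverse Laplace transform in $y$, a device used for Stokes constants in \cite{PRG,FFHM}. This gives an infinite Volterra system on $0\le\tau\le1$, in which the second harmonic satisfies $(\tau^2-1)V_2=S$. Decay in a half-plane forces $S(1)=0$. On the other hand, most kernels of the system have a sign, and a comparison with two explicit polynomials yields $S(\tau)\ge10^{-3}\tau^5$.

\subsection{About breathers with several humps}
We do not exclude breathers of large amplitude, or small ones made of several widely separated humps. In the latter, the radiation emitted by one hump would have to be absorbed exactly by the others. With one radiating mode this can happen at isolated parameter values \cite{MHO}, so a single Stokes constant is not expected to rule it out. The restriction to one hump also appears in \cite{GGSZ}.

\subsection{Organization of this paper}
Section \ref{S2} states the two propositions on which the proof rests. The first is proved in Section \ref{S3}, and the second in Sections \ref{S4} and \ref{S5}. They are combined in Section \ref{S6}.

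\medskip
\noindent{\bf Notations.} We write $\T=\R/2\pi\Z$, with normalized measure, and $f=\sum f_ne^{in\theta}$. The norm of the algebra $H^1(\T)$ is $\|\cdot\|$. For functions of $\tau\ge0$ we put $f*g(\tau)=\int_0^\tau f(\tau-s)g(s)\,ds$.

\section{Outer and inner problems}\label{S2}

\subsection{The formal series}
Put $\phi=1-2v$, $\theta=\omega t$ and $N(v)=3v^2-2v^3$. Then \eqref{phi4} becomes
\begin{equation}\label{v}
\omega^2v_{\theta\theta}-v_{xx}+v=N(v),\qquad\text{that is,}\qquad v_n''-\lambda_n^2v_n=-N(v)_n,\quad \lambda_n^2=1-n^2\omega^2 .
\end{equation}
Let $\zeta=\ve\sech(\ve x)$ and $c=1/\sqrt{12}$. We need the series of \cite{DHN} in the following form.

\begin{lem}\label{formal}
Equation \eqref{v} has a formal solution $\sum_{k\ge1}p_k(\ve,\zeta,\theta)$, with
\[
p_1=2c\zeta\cos\theta,\qquad p_2=c^2\zeta^2(6-2\cos2\theta).
\]
Each $p_k$ is a homogeneous polynomial of degree $k$ in $(\ve,\zeta)$, even in $\ve$ and divisible by $\zeta$. It is a cosine polynomial in $\theta$ with harmonics $n\equiv k\pmod2$ only. The harmonics $n\ne\pm1$ are divisible by $\zeta^2$.
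\end{lem}

\begin{proof}
Write \eqref{v} as $(\partial_\theta^2+1)v=(\partial_x^2+\ve^2\partial_\theta^2)v+N(v)$, and note that
\[
\partial_x^2\zeta^j=j^2\ve^2\zeta^j-j(j+1)\zeta^{j+2}.
\]
The equation of degree $k$ gives the harmonics $n\ne\pm1$ of $p_k$ in terms of earlier polynomials. The first harmonic of the equation of degree three holds because $24c^2=2$.

For odd $k\ge3$, the first harmonic $2f\cos\theta$ of $p_k$ is fixed at degree $k+2$ by an equation
\[
\mathcal Lf:=(\partial_x^2-\ve^2+6\zeta^2)f=F .
\]
The known term $F$ comes from $N$ and is odd in $\zeta$, so it is divisible by $\zeta^3$. Since
\[
\mathcal L\zeta^j=(j^2-1)\ve^2\zeta^j-(j-2)(j+3)\zeta^{j+2},
\]
this is an invertible triangular system for the coefficients of $\zeta,\zeta^3,\dots,\zeta^k$ in $f$.
\end{proof}

\subsection{Continuation towards the pole}
Given $M\ge2$ and $K\ge1$, put $H=\pi/(2\ve)$, $x_0=-MH$, and
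\[
D=\{x\in\mathbb C:\ H-|\ima x|>K,\ \re x>-M(H-|\ima x|)\},\qquad \ell(x)=\re x+2M(H-|\ima x|).
\]
For small $\ve$, the set $D$ is convex, is stable under translations to the right, and has its left vertex at $x_0$. It contains the half-strip $\re x>-1$, $|\ima x|<H-K$. On $D$ we have $\ell\ge K$, and $\ell$ is comparable to the distance to $\{\pm iH\}$, with constants depending on $M$.

\begin{prop}\label{outer}
For each $M\ge2$ there exist $K,C,\delta>0$ with the following property. Let $v$ correspond to a breather with $\omega\in[\frac23,1)$ and $\sup|v|\le\delta$. Then $\ve^2\le C\sup|v|$. After a translation in $\theta$ and $x$, the function $x\mapsto v(\cdot,x)\in H^1(\T)$ extends holomorphically to $D$, and
\begin{equation}\label{outerest}
\|v-p_1-\dots-p_4\|\le C\ell^{-5}\qquad\text{on }D\cap\{\re x\ge x_0/2\}.
\end{equation}
On the same set, the part of $v$ which is odd in $\theta$ has norm at most $Ce^{x_0/4}$.
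\end{prop}

\subsection{The inner equation}
At $x=iH-iy$ we have $\zeta=\ve/\sin(\ve y)$, which tends to $1/y$ as $\ve\to0$. The limit of \eqref{v} in this variable is
\begin{equation}\label{inner}
u_{yy}+u_{\theta\theta}+u=N(u).
\end{equation}

\begin{prop}\label{stokes}
For no $K$ does \eqref{inner} have a holomorphic solution $u:\{\re y>K\}\to H^1(\T)$ which is even in $\theta$ and satisfies, in the whole half-plane,
\begin{equation}\label{innerexp}
\Big\|u-\sum_{k=1}^4p_k(0,1/y,\theta)\Big\|\le C|y|^{-5}.
\end{equation}
\end{prop}

\section{The outer region}\label{S3}

In this section we prove Proposition \ref{outer}. Constants may depend on $M$.

\subsection{Decay on the real line}
The quantity $\int_\T(v_x^2+\omega^2v_\theta^2-v^2(1-v)^2)$ is independent of $x$ by \eqref{v}. It is integrable in $x$, so it vanishes. Let $E=\sum_{|n|\le1}|v_n|^2$. Since $4\omega^2\ge\frac{16}9$, for small $\delta$ we get $\|v\|^2\le CE$. Then \eqref{v} gives
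\[
E''\ge(2\ve^2-CE^{1/2})E .
\]
Now $E\not\equiv0$ and $E\to0$ at $\pm\infty$, so $E$ is not convex. This proves $\ve^2\le C\sup|v|$. For large $x$ we have $E''\ge(1.3\ve)^2E$, and the maximum principle gives
\begin{equation}\label{decay}
\|N(v)\|\le CE=O(e^{-1.3\ve x}),\qquad x\to+\infty .
\end{equation}

To solve $r_n''-\lambda_n^2r_n=F_n$, on $D$ or on $(x_0,\infty)$, we use the operator
\begin{align*}
(\G F)_n(x)&=\int_0^\infty\frac{\sinh(\lambda_ns)}{\lambda_n}F_n(x+s)\,ds,\qquad n\ne0,\\
(\G F)_0(x)&=-\frac12\int_0^\infty e^{-s}F_0(x+s)\,ds-\frac12\int_{x_0}^xe^{x'-x}F_0(x')\,dx'.
\end{align*}
The last integral is over a segment, whose slope is at most $1/M$. Recall that $\lambda_{\pm1}=\ve$, and that for $|n|\ge2$ the number $\lambda_n$ is imaginary and of size comparable to $|n|$. The operator $\G$ preserves holomorphy.

\subsection{A solution in the complex domain}

\begin{lem}\label{vplus}
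If $K$ is large and $\ve$ is small, \eqref{v} has a holomorphic solution $v^+$ on $D$, even in $\theta$, with $\|v^+-p_1-\dots-p_4\|\le C\ell^{-5}$. As $x\to+\infty$ on the real line, $v^+=2c_\ve e^{-\ve x}\cos\theta+O(e^{-3\ve x/2})$ for some $c_\ve>0$.
\end{lem}

\begin{proof}
We have $|\cosh\ve x|^2=\sinh^2(\ve\re x)+\sin^2(\ve(H-|\ima x|))$. Treating $\ve\re x\le1$ and $\ve\re x\ge1$ separately, we find on $D$
\[
\ve^j|\zeta|\le C_j\ell^{-1-j}e^{-\frac34\ve\re x}\le C_j'\ell^{-1-j},\qquad |\zeta'|\le|\zeta|(\ve+|\zeta|)\le C\ell^{-2}.
\]
In particular $\|p_k\|\le C_k\ell^{-k}$. Let $L\ge5$ be an integer, to be fixed first, and take $K$ large in terms of $L$. Put
\[
v^a=p_1+\dots+p_{L+2},\qquad\rho=\ell^{-L}e^{-\frac32\ve\re x}.
\]
The residual $F^a=N(v^a)-\omega^2v^a_{\theta\theta}+v^a_{xx}-v^a$ has only terms of degree at least $L+3$. It is divisible by $\zeta^2$, because the linear part of \eqref{v} maps $\zeta\cos\theta$ to $2\zeta^3\cos\theta$. Hence $\|F^a\|\le C_L\rho\ell^{-3}$. We seek $v^+=v^a+r$, where $r$ is holomorphic, even in $\theta$, and solves
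\begin{equation}\label{fix}
r=-\G\big(N(v^a+r)-N(v^a)+F^a\big).
\end{equation}
Write $r=2r_1\cos\theta+r_\perp$ and define
\[
|r|_1=\sup_D\frac{|r_1|+\ell|r_1'|}{\rho},\qquad|r|_\perp=\sup_D\frac{\ell\|r_\perp\|}{\rho}.
\]
Below, $C$ is independent of $L$, $K$ and $\ve$. Since $\ell(x+s)=\ell(x)+s$,
\[
\int_0^\infty s^je^{\ve s}(\rho\ell^{-2})(x+s)\,ds\le\frac1L(\rho\ell^{j-1})(x),\qquad j=0,1 .
\]
Also, the logarithms of $\rho\ell^{-1}$ and $\rho\ell^{-2}$ are $\frac14$-Lipschitz, so the zero mode of $\G$ is bounded for these weights. It follows that
\[
\|F\|\le\rho\ell^{-2}\quad\Longrightarrow\quad|\G F|_1+|\G F|_\perp\le C/L .
\]
Next let $F=6p_1\cdot2r_1\cos\theta$. It has only the harmonics $0,\pm2$, and $\|F\|+\ell\|F'\|\le C|r|_1\rho\ell^{-1}$. One integration by parts in the modes $\pm2$ gives
\[
|\G F|_1=0,\qquad|\G F|_\perp\le C|r|_1 .
\]
Finally, if $r,\tilde r$ lie in the unit ball for the norm $|\cdot|_1+L^{-1/2}|\cdot|_\perp$, then
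\[
N(v^a+r)-N(v^a+\tilde r)=(6p_1+B)(r-\tilde r),\qquad\|B\|\le C\ell^{-2}.
\]
Thus the right side of \eqref{fix} has Lipschitz constant at most $CL^{-1/2}$ on this ball, and its norm at $r=0$ is at most $C_L/K$. For $L$ and then $K$ large it has a fixed point. The terms of $v^a$ linear in $\zeta$ give $c_\ve=2c\ve(1+O(\ve^2))$.
\end{proof}

\subsection{Proof of Proposition \ref{outer}}
Suppose that $d_n''-\lambda_n^2d_n=F_n$ on $(x_0,\infty)$, that $d\to0$ at $+\infty$, and that $\|F\|=O(e^{-\gamma x})$ with $\ve<\gamma<1$. Then
\begin{equation}\label{ode}
d=\G F+\kappa e^{x_0-x}+e^{-\ve x}(c_+e^{i\theta}+c_-e^{-i\theta}),\qquad\|\G F\|=O(e^{-\gamma x}),
\end{equation}
for some constants $\kappa,c_\pm$. By \eqref{decay} this applies to $v$, with $c_-=\overline{c_+}$. If $c_+\ne0$, translate $v$ so that $c_+=c_\ve$, and put $\tilde v=v^+$. If $c_+=0$, put $\tilde v=0$.

In both cases $d=v-\tilde v$ is $O(e^{-1.3\ve x})$, and $\|N(v)-N(\tilde v)\|=O(e^{-\ve x})\|d\|$. Finitely many applications of \eqref{ode} give $\|d\|=O(e^{-x/2})$ and
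\begin{equation}\label{fibre}
d=\kappa e^{x_0-x}-\G\big(N(\tilde v+d)-N(\tilde v)\big).
\end{equation}
The operator $\G$ is bounded for the norm $|d|_*=\sup e^{\re(x-x_0)/2}\|d(x)\|$, uniformly for small $\ve$, both on $(x_0,\infty)$ and on $D$. On the real half-line, $\|v\|+\|\tilde v\|\le C(\delta+K^{-1})$. Therefore $|d|_*\le2|\kappa|$. Letting $x\downarrow x_0$ in \eqref{fibre} then gives $|\kappa|\le C(\delta+K^{-1})$.

If $\tilde v=0$, this argument works with any real number in place of $x_0$. Sending that number to $-\infty$ gives $v=0$, which is excluded. Hence $\tilde v=v^+$.

Since $\kappa$ and $\sup_D\|v^+\|$ are small, \eqref{fibre} is a contraction on a small ball of holomorphic functions on $D$. By the same contraction estimate, its fixed point equals $d$ on the real half-line. So $v$ extends to $D$, and
\[
\|v-v^+\|\le e^{-\re(x-x_0)/2}.
\]
For $\re x\ge x_0/2$ we have $\ell\le3\re(x-x_0)$. The proposition now follows from Lemma \ref{vplus}. \qed

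\section{The inner region: auxiliary lemmas}\label{S4}

In this section and the next we assume that a solution $u$ as in Proposition \ref{stokes} exists.

\subsection{A Volterra system}
Equation \eqref{inner} expresses $u_{\theta\theta}$ through $u$ and $u_{yy}$. By Cauchy's estimates, \eqref{innerexp} therefore holds in $H^3(\T)$ after increasing $K$. We may also assume that $u$ is small, and put $w=u/(1-u)$. Then $1-2u=(1-w)/(1+w)$, and \eqref{inner} becomes
\begin{equation}\label{w}
w_{yy}+w_{\theta\theta}+w=2w_y^2+2w_\theta^2+w^2-w(w_{yy}+w_{\theta\theta}).
\end{equation}
The function $w$ has an expansion like \eqref{innerexp}, with the same first term and the same parity of harmonics. By Laplace inversion,
\[
w(\theta,y)=\int_0^\infty V(\theta,\tau)e^{-(\sqrt3y+3)\tau}\,d\tau ,
\]
where $V$ is exponentially bounded and \emph{continuous} on $[0,\infty)$ with values in $H^3(\T)$. Indeed, $y^{-k}$ corresponds to $3^{k/2}e^{3\tau}\tau^{k-1}/(k-1)!$. The remainder is integrable on vertical lines, and contributes a continuous function which is $O(\tau^4)$. Thus $V_{-n}=V_n$, the sum $\sum(1+n^2)|V_n|$ is continuous, and
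\begin{equation}\label{init}
2V_1=e^{3\tau}(1+a_2\tau^2)+O(\tau^4),\qquad V_0=O(\tau)
\end{equation}
for some constant $a_2$.

For $0\le s\le\tau\le1$ put $Q=6s(\tau-s)-\tau^2$, so that $-\tau^2\le Q\le\tau^2/2$. Define the symmetric bracket
\[
[f,g]_\gamma(\tau)=\int_0^\tau(Q+\gamma)f(\tau-s)g(s)\,ds .
\]
Its kernel is nonnegative for $\gamma\ge1$. Equation \eqref{w} transforms into
\begin{equation}\label{V}
\Big(\tau^2-\frac{n^2-1}3\Big)V_n=\frac12\sum_{j+k=n}[V_j,V_k]_{\gamma(j,k)},\qquad\gamma(j,k)=\frac{j^2+k^2-4jk+2}3 .
\end{equation}
Brackets of polynomials are computed from
\begin{equation}\label{mono}
[\tau^i,\tau^j]_\gamma=\frac{i!\,j!\,\tau^{i+j+1}}{(i+j+1)!}\Big(\gamma+\Big(\frac{6(i+1)(j+1)}{(i+j+2)(i+j+3)}-1\Big)\tau^2\Big).
\end{equation}
In particular $[1,1]_0=[1,\tau]_0=0$. Together with $\gamma(1,1)=0$, this is the cancellation gained by passing to $w$. We write
\[
P=V_0,\qquad\al=2V_1,\qquad b=-V_2,\qquad S=(1-\tau^2)b .
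\]

\begin{lem}\label{start}
The functions $V_n$ are real on $[0,1]$. As $\tau\to0$,
\begin{gather*}
\al=1+3\tau+\tfrac{11}6\tau^2-\tfrac72\tau^3+O(\tau^4),\qquad P=2\tau+6\tau^2+\tfrac19\tau^3-\tfrac{53}3\tau^4+O(\tau^5),\\
S=\tfrac1{45}\tau^5+O(\tau^6),\qquad V_3=O(\tau^6),\qquad\sum_{n\ge4}n^2|V_n|=O(\tau^9).
\end{gather*}
\end{lem}

\begin{proof}
By \eqref{init} and \eqref{mono}, $[\al,\al]_0=O(\tau^5)$. Sum the absolute values of \eqref{V} over $n\ge2$ and apply Gronwall's lemma. This gives $\sum_{n\ge2}n^2|V_n|=O(\tau^5)$. The sums over $n\ge3$ and $n\ge4$ are then $O(\tau^6)$ and $O(\tau^9)$, the latter because $\gamma(1,3)=0$.

The system is invariant under $V\mapsto e^{-3\tau}V$. The equation $n=0$ gives $e^{-3\tau}P=2\tau+p\tau^3+O(\tau^5)$ with $p=\frac43a_2-\frac{16}3$. The equation $n=1$ gives $p=\frac{10}3a_2$. So $a_2=-\frac83$ and $p=-\frac{80}9$, and the expansions follow.

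For reality, note that $(\overline{V_n})$ also solves \eqref{V}. Let $f=|\ima V_1|$ and $g=\sum_{n\ne\pm1}(1+n^2)|\ima V_n|$. On any $[0,T]$ with $T<1$, taking imaginary parts gives
\[
g\le C\,1*(f+g),\qquad \tau^2f\le C(\tau*f+1*g).
\]
The expansions show $f=O(\tau^4)$. Suppose $f=O(\tau^k)$ with $k\ge4$, and let $F(T)=\sup_{(0,T]}\tau^{-k}f$. Then $g\le CF(T)\tau^{k+1}$. The modes $|n|\ge2$ contribute at most $CF(T)\tau^{k+3}$ to $g$, again because $\gamma(1,1)=0$. The equations $n=0,1$ then give
\[
F(T)\le\Big(\frac6{(k+1)(k+2)}+CT\Big)F(T).
\]
Taking $k=4$, we see that $f$ and $g$ vanish near $0$. Gronwall's lemma and continuity extend this to $[0,1]$.
\end{proof}

\subsection{Two polynomials}
We compare $\al$ and $P$ with
\begin{align*}
\al_*&=1+3\tau+\tfrac{11}6\tau^2-3.5\tau^3-2.6\tau^4+12.8\tau^5-12.4\tau^6+4\tau^7,\\
P_*&=2\tau+6\tau^2+\tfrac19\tau^3-17.7\tau^4-3\tau^5+72\tau^6-90.5\tau^7+34.8\tau^8 .
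\end{align*}
The decimals here are exact. Define $R_0,R_1,R_2$ by
\begin{align*}
\tau^4R_0&=\tfrac32[P_*,P_*]_{2/3}+\tfrac34[\al_*,\al_*]_{8/3}-(1+3\tau^2)P_*,\\
\tau^5R_1&=[P_*,\al_*]_1-\tau^2\al_*,\qquad\qquad\tau^5R_2=[\al_*,\al_*]_0,
\end{align*}
and put
\[
a=1+3.3\tau,\qquad q=2\tau+6.2\tau^2-3.1\tau^3 .
\]

\begin{lem}\label{poly}
On $[0,1]$ we have
\begin{gather}
1+0.11\tau^3\le\al_*\le a-0.11\tau^3,\qquad2\tau+0.2\tau^4\le P_*\le\min(4\tau,q)-0.2\tau^4,\label{P1}\\
|R_0|\le0.06(1+3\tau^2),\qquad|R_1|\le0.014,\qquad0.175(1+\tau)\le R_2\le0.422-0.06\tau .\label{P2}
\end{gather}
\end{lem}

\begin{proof}
By \eqref{mono}, the $R_j$ are polynomials with rational coefficients. The table gives their first coefficients in the Chebyshev basis $T_k(2\tau-1)$, multiplied by $10^4$ and rounded.
\[
\begin{array}{c|rrrrrrr}
k&0&1&2&3&4&5&6\\ \hline
R_0&275&190&343&250&-159&-818&-505\\
R_1&-8&52&30&-2&-17&12&-10\\
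R_2&3141&837&-510&56&29&-10&0
\end{array}
\]
In each row, the rounding errors and the omitted coefficients have total absolute value less than $4\cdot10^{-4}$. The bound on $R_1$ follows from $|T_k|\le1$.

The tabulated polynomials for $R_0$ and $R_2$ satisfy the bounds in \eqref{P2} with a margin greater than $0.002$. The smallest margins, all close to $0.003$, occur near $\tau=0.37$ for $R_0$, and at $\tau=0$ and near $\tau=0.78$ for $R_2$. These assertions and \eqref{P1} are inequalities between explicit polynomials of degree at most eight, which can be checked directly.
\end{proof}

\subsection{Majorants}
Let $\beta=\tau^5/(1-\tau^2)$ and
\[
h_*=\tau^{-2}\,a*\beta=\sum_{k=5,7,\dots}\Big(\frac{\tau^{k-1}}{k+1}+\frac{3.3\,\tau^k}{(k+1)(k+2)}\Big).
\]
The numbers $\mu_j=\int_0^1(1-s)^j\beta(s)\,ds$ satisfy $\mu_1=\frac{47}{60}-\log2$ and $\mu_{j+1}=2\mu_j-\frac{5!(j-1)!}{(j+5)!}$. To within $10^{-6}$,
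\begin{equation}\label{mu}
(\mu_1,\dots,\mu_5)=(0.090186,\ 0.013706,\ 0.003602,\ 0.001251,\ 0.000518).
\end{equation}

\begin{lem}\label{major}
The following hold for $0<\tau<1$.
\begin{enumerate}
\item Let $f=\sum_{k\ge3}f_k\tau^k$ with $f_k\ge0$. Then $[a,f]_\gamma\le\gamma\,a*f$. If $f_3=0$, also $[\tau,f]_1\le\frac{15}{14}\,\tau*f$.
\item $\tau^j*\beta\le\mu_j\tau^{j+6}$ for $j\ge1$, and $(\beta/\tau)*(\beta/\tau)\le\tau^9/280$.
\item $h_*\le0.246\,\beta/\tau$, \ $\tau*h_*\le0.0143\,\tau^6$, \ and \ $a*h_*\le\tau^5/30+0.152\,\tau^6$.
\end{enumerate}
\end{lem}

\begin{proof}
Item 1 follows from \eqref{mono}. The coefficient of $\tau^2$ in the last factor there is nonpositive for $i\le1$, $j\ge5$, and the cases $j=3,4$ are computed directly.

For item 2, rescale the integrals to $[0,1]$ and use $\beta(\tau s)\le\tau^5\beta(s)$ and $(1+s)(2-s)\ge2$.

The first bound of item 3 is termwise. Summing the series gives $\int_0^1h_*<0.1381$ and $\int_0^1(1-s)h_*<0.01423$. The other two bounds follow, because $\tau*h_*$ and $a*h_*-\tau^5/30$ are series with nonnegative coefficients starting at $\tau^6$.
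\end{proof}

\section{The inner region: estimate of the second harmonic}\label{S5}

\subsection{Scheme}
We separate from $\al$ and $V_3$ the terms driven directly by $b$. Define
\[
h=\tau^{-2}[\al_*,b]_5,\qquad A=\al+h,\qquad\xi=A-\al_*,\qquad\eta=P-P_* .
\]
Let $\psi(\tau,s)=(\frac13-Q)A(\tau-s)$ and $\psi^\circ=\min(\max(\psi,0),\frac43)$. Put
\[
g=\frac1{2(\frac83-\tau^2)}\int_0^\tau\psi^\circ(\tau,s)b(s)\,ds,\qquad Z=|V_3+g|+\sum_{n\ge4}\frac{n^2-4}5|V_n| .
\]
The terms which are quadratic in small quantities are
\[
e_n=\frac12\sum_{j+k=n}[U_j,U_k]_{\gamma(j,k)},\qquad\text{where }U_0=0,\quad U_{\pm1}=-\frac h2,\quad U_j=V_j\ \ (|j|\ge2).
\]
In this notation, the equations $n=0,1,2$ of \eqref{V} read
\begin{align}
(1+3\tau^2)\eta&=\tau^4R_0+\tfrac32[P+P_*,\eta]_{2/3}+\tfrac34[A+\al_*,\xi]_{8/3}-\tfrac32[A,h]_{8/3}+3e_0,\label{E0}\\
\tau^2\xi&=\tau^5R_1+[P,\xi]_1-[P,h]_1+[\al_*,\eta]_1-[\xi,b]_5+2e_1,\label{E1}\\
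S&=\tfrac18\tau^5R_2+\tfrac18[A+\al_*,\xi]_0-\tfrac14[A,h]_0-[P,b]_2+\tfrac12[A,V_3]_8+e_2 .\label{E2}
\end{align}
For $n\ge3$ we have
\begin{equation}\label{En}
\Big(\tau^2-\frac{n^2-1}3\Big)V_n=[P,V_n]_{\gamma(0,n)}+\tfrac12[A,V_{n-1}]_{\gamma(1,n-1)}+\tfrac12[A,V_{n+1}]_{\gamma(-1,n+1)}+e_n .
\end{equation}

Set $\sigma=0.053$. We shall prove that on $(0,1)$
\begin{equation}\label{boot}
|\xi|\le0.11\,\tau^3,\qquad|\eta|\le0.2\,\tau^4,\qquad Z\le0.004\,\tau^7,\qquad0\le S\le\sigma\tau^5 .
\end{equation}
For small $\tau$ we have $\psi=\psi^\circ$. Lemma \ref{start} and \eqref{En} then give $\xi=O(\tau^4)$, $\eta=\tau^4/30+O(\tau^5)$ and $Z=O(\tau^8)$. So \eqref{boot} holds near zero. By continuity, it suffices to assume \eqref{boot} on $(0,T]$, with $T<1$, and to derive the strict inequalities there.

\subsection{The estimates}

\noindent{\bf Step 1. First consequences.} By \eqref{P1}, \eqref{boot} and Lemma \ref{major},
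\begin{equation}\label{cons}
\begin{gathered}
0\le A,\al_*\le a,\qquad2\tau\le P,P_*\le\min(4\tau,q),\\
0\le b\le\sigma\beta,\qquad0\le h\le5\sigma h_*\le0.066\,\beta/\tau,\qquad0\le g\le0.4\,\sigma\,(1*\beta)\le0.0036\,\beta .
\end{gathered}
\end{equation}
With $\nu_j=(j^2+3)/2$ we have $|Q+\gamma(j,k)|\le\nu_j\nu_k$, and
\[
\sum_{j\in\Z}\nu_j|U_j|\le2h+7b+12(g+Z)\le0.6\,\beta/\tau .
\]
Lemma \ref{major}(2) gives
\begin{equation}\label{quad}
|e_0|+2\sum_{n\ge1}|e_n|\le0.00065\,\tau^9 .
\end{equation}

\medskip
\noindent{\bf Step 2. The zero mode.} The three brackets in \eqref{E0}, with their coefficients, are bounded respectively by
\begin{gather*}
\tfrac32\cdot\tfrac76\cdot8\cdot0.2\,(\tau*\tau^4)\le0.0934\,\tau^6,\qquad0.44\,a*\tau^3=(0.11+0.0726\tau)\tau^4,\\
20\sigma\,a*h_*\le(0.0354\tau+0.1612\tau^2)\tau^4 .
\end{gather*}
Together with $3|e_0|$, they sum to at most $(0.11+0.108\tau+0.257\tau^2)\tau^4\le0.135(1+3\tau^2)\tau^4$. By \eqref{P2}, $|\eta|\le0.195\,\tau^4$.

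\medskip
\noindent{\bf Step 3. The first harmonic.} From \eqref{mono}, $[4\tau,\tau^3]_1\le\frac8{35}\tau^5$ and $[a,\tau^4]_1\le0.261\,\tau^5$. We estimate the six terms of \eqref{E1} in order:
\[
\frac{|\xi|}{\tau^3}\le0.014+\tfrac8{35}\cdot0.11+\tfrac{15}{14}\cdot20\sigma\cdot0.0143+0.2\cdot0.261+5.5\cdot0.11\,\sigma\mu_3+0.00065<0.109 .
\]

\medskip
\noindent{\bf Step 4. The higher harmonics.} For $n=3$, the term of \eqref{En} containing $V_2$ equals $\frac12\int_0^\tau\psi b$. We first compare $\psi$ with $\psi^\circ$. Put $r=1-s/\tau$, so that $A(\tau-s)\le1+3.3r$.

The function $\psi$ can be negative only for $\frac13<r<\frac23$, and there $|\psi|\le3.2\tau^2/6$. For $r\le\frac34$ we have $\psi\le\frac43$. This is clear when $Q\ge0$. When $Q<0$ we have $r<0.22$, and
\[
\psi\le\big(\tfrac43-6r(1-r)\big)(1+3.3r)\le\tfrac43 .
\]
For $r>\frac34$ we use $\psi-\frac43\le4.4\tau$. Therefore
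\[
\int_0^\tau|\psi-\psi^\circ|\,b\le\sigma\tau\Big(0.534\int_0^{2\tau/3}\beta+4.4\int_0^{\tau/4}\beta\Big)\le0.0143\,\sigma\tau^7 .
\]

The factor on the left of \eqref{En} has modulus at least $(n^2-4)/3$. We sum over $n\ge3$ and write $V_3=(V_3+g)-g$ on the right. We use $\gamma(1,3)=0$, and
\[
\frac{3(\gamma(0,n)+\frac12)}{n^2-4}\le\frac52\quad(n\ge3),\qquad\frac{3(\gamma(1,n)+\gamma(-1,n)+1)}{2(n^2-4)}\le\frac{41}{24}\quad(n\ge4).
\]
The result is
\[
Z\le0.3\int_0^\tau|\psi-\psi^\circ|\,b+\big(\tfrac52P+0.3a\big)*g+\big(\tfrac52P+\tfrac{41}{24}a\big)*Z+0.6\sum_{n\ge3}|e_n| .
\]
Since $P\le2\tau+6.2\tau^2$, the second term is at most
\[
\sigma\big(\mu_2+\tfrac{6.2}3\mu_3+0.12(\mu_1+1.65\mu_2)\big)\tau^7\le0.0347\,\sigma\tau^7,
\]
and $(\frac52P+\frac{41}{24}a)*\tau^7\le0.405\,\tau^7$. Hence
\[
Z/\tau^7\le0.039\,\sigma+0.405\cdot0.004+0.0002<0.0039 .
\]

\medskip
\noindent{\bf Step 5. Upper bound for $S$.} Rewrite \eqref{E2} as
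\begin{equation}\label{Ssplit}
S=\tfrac18\tau^5R_2-\tfrac14[A,h]_0-[P,b]_2-\tfrac12[A,g]_8+\mathcal E,
\end{equation}
where $\mathcal E=\frac18[A+\al_*,\xi]_0+\frac12[A,V_3+g]_8+e_2$. Direct integration gives
\[
\int_0^1|6s(1-s)-1|\,a(1-s)\,s^3\,ds<0.163 .
\]
Consequently
\begin{equation}\label{err}
|\mathcal E|\le\Big(\tfrac14\cdot0.11\cdot0.163+4\cdot0.004\big(\tfrac18+\tfrac{3.3}{72}\big)+0.00033\Big)\tau^6\le0.0076\,\tau^6 .
\end{equation}
We claim that
\begin{equation}\label{dom}
-\tfrac14[A,h]_0\le[P,b]_2+10^{-5}\tau^5 .
\end{equation}
On the left, only the set where $Q<0$ contributes positively. It is contained in $\{s<0.22\tau\}\cup\{s>0.78\tau\}$. On the first part $h(s)\le0.07s^4$, and the contribution is less than $10^{-5}\tau^5$.

On the second part, put $z=(\tau-s)/s$. Then $\tau-s\le z\le0.3$, and
\[
-Q\,a(\tau-s)\le s^2(1-4z+z^2)(1+3.3z)\le s^2 .
\]
Also $s^2h(s)\le5.5\,(a*b)(s)$. So this part contributes at most
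\[
\frac{11}8\int_{0.78\tau}^\tau a*b=\frac{11}8\int_0^\tau\chi(\tau-s)b(s)\,ds,\qquad\chi(r)=\int_{\max(r-0.22\tau,\,0)}^ra .
\]
For $r\le0.22\tau$ we have $\chi(r)=r+1.65r^2\le1.37r$, and beyond that point $\chi'<1$. Thus $\frac{11}8\chi(r)\le2r\le P(r)$. Since $Q+2\ge1$ and $b\ge0$, this proves \eqref{dom}.

As $[A,g]_8\ge0$, we conclude from \eqref{P2} and \eqref{Ssplit}--\eqref{dom} that
\[
S/\tau^5\le\tfrac18(0.422-0.06\tau)+10^{-5}+0.0076\,\tau<0.0529<\sigma .
\]

\medskip
\noindent{\bf Step 6. Lower bound for $S$.} We now bound the three brackets in \eqref{Ssplit} from above. With $r=1-s/\tau$ we have $Q+2\le(2-\tau^2)(1+6r-6r^2)$ and $q(\tau r)\le\tau q(r)$. By \eqref{mu},
\[
[P,b]_2\le\sigma\tau^7(2-\tau^2)\big(2\mu_1+18.2\mu_2+22.1\mu_3-55.8\mu_4+18.6\mu_5\big)\le0.45\,\sigma\tau^7(2-\tau^2).
\]
Next, $Q\le8s^2(\tau-s)^2/\tau^2$, so that
\[
\tfrac14[A,h]_0\le10\sigma\tau^{-2}\,(\tau^2a)*a*\beta\le10\sigma\big(\tfrac13\mu_3+1.1\mu_4+0.5445\mu_5\big)\tau^7\le0.029\,\sigma\tau^7 .
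\]
Lastly, by \eqref{cons} and Lemma \ref{major},
\[
\tfrac12[A,g]_8\le1.6\,\sigma(\mu_1+1.65\mu_2)\tau^7\le0.181\,\sigma\tau^7 .
\]
We combine these bounds with \eqref{P2}, \eqref{err} and $\tau^2(2-\tau^2)\le\tau(2-\tau)$:
\begin{equation}\label{lower}
\begin{aligned}
S/\tau^5&\ge\tfrac18\cdot0.175(1+\tau)-0.0076\,\tau-\sigma\big(0.45\,\tau(2-\tau)+0.21\,\tau^2\big)\\
&=0.021875-0.033425\,\tau+0.01272\,\tau^2>0.001 .
\end{aligned}
\end{equation}

\subsection{Proof of Proposition \ref{stokes}}
Steps 2--6 improve every inequality in \eqref{boot}. Hence \eqref{boot} and \eqref{lower} hold on $(0,1)$. But $V_2$ is continuous at $\tau=1$, so $S=(\tau^2-1)V_2$ tends to zero there. This contradicts \eqref{lower}. \qed

\section{Nonexistence of single-hump breathers}\label{S6}

Theorem \ref{main} is a consequence of the following description of any small breather.

\begin{thm}\label{humps}
For each $R\ge1$ there exist $\delta,C>0$ such that the following holds. Let $\phi$ be a breather with $\omega\in[\frac23,1)$ and $\sup|\phi-1|\le\delta$. Then $\ve^2\le C\sup|\phi-1|$, and there are $X_\pm,\theta_\pm\in\R$ such that
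\begin{equation}\label{ends}
\Big|\phi(t,x)-1+\frac{2\ve}{\sqrt3}\sech\big(\ve(x-X_\pm)\big)\cos(\omega t-\theta_\pm)\Big|\le C\ve^2\qquad\text{for }\pm\ve(x-X_\pm)\ge-R,
\end{equation}
and
\begin{equation}\label{sep}
\ve(X_+-X_-)>R .
\end{equation}
\end{thm}

\begin{proof}
Choose $M$ with $M\pi/4\ge R+1$. Apply Proposition \ref{outer} to $v(\theta,x)$ and to $v(\theta,-x)$. The two translations define $X_\pm$ and $\theta_\pm$. On the real part of $D$ we have $\ell\ge MH$. So \eqref{outerest} implies \eqref{ends} and, since $p_2$ has no first harmonic,
\begin{equation}\label{first}
v_1(x)=c\,\ve\,e^{-i\theta_\pm}\sech\big(\ve(x-X_\pm)\big)+O(\ve^3)\qquad\text{for }\pm\ve(x-X_\pm)\ge-R-1 .
\end{equation}

Suppose that \eqref{sep} fails along a sequence of breathers with $\sup|v|\to0$. Then $\ve\to0$. Evaluating both formulas \eqref{first} at $X_-$ excludes $\ve(X_--X_+)>R$. Both are therefore valid for $\ve|x-X_+|\le1$. Comparing them on this interval gives
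\[
X_+-X_-=O(\ve),\qquad e^{i(\theta_+-\theta_-)}\to1 .
\]
Translate so that $X_+=\theta_+=0$. The two holomorphic extensions of $v$ are defined on the parts $\re x>-1$ and $\re x<X_-+1$ of the strip $|\ima x|<H-K$. These parts overlap, and the extensions agree there because they agree for real $x$. So $v$ is holomorphic in the whole strip. Put
\[
u^\ve(\theta,y)=v(\theta,iH-iy),\qquad K<\re y<H .
\]
By \eqref{outerest}, used on each side, $\|u^\ve\|\le C/|y|$. By Montel's theorem and the compactness of $H^1(\T)\subset C(\T)$, a subsequence converges locally uniformly to a solution $u$ of \eqref{inner}. This solution is holomorphic on $\re y>K$ with values in $H^1(\T)$.

On both sides, the terms $p_k$ converge to $p_k(0,1/y,\theta)$. Hence \eqref{innerexp} holds in the whole half-plane. By the last assertion of Proposition \ref{outer}, $u$ is even in $\theta$. This contradicts Proposition \ref{stokes}.
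\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $R=2$ in Theorem \ref{humps}. The points $X_-<X_+-2/\ve<X_+$ satisfy
\[
m(X_\pm)=\frac{2\ve}{\sqrt3}+O(\ve^2),\qquad m(X_+-2/\ve)=\frac{2\ve}{\sqrt3}\sech2+O(\ve^2).
\]
Since $\sech2<\frac12$, the breather does not have a single hump when $\delta$ is small. Moreover, at least one of the points $X_\pm$ satisfies $\ve|X_\pm|>1$. At that point the amplitude in \eqref{DHN} is at most $\frac{2\ve}{\sqrt3}\sech1$, which proves the second assertion.
\end{proof}

\end{document}
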